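# Full conformal field theories in all genera from strongly finite vertex operator algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a simple, self-contragredient, $C_2$-cofinite vertex operator algebra of CFT type, rational or logarithmic. We construct and classify all closed and open-closed conformal field theories over $V$ with simple bulk algebra. Their correlators are defined on Riemann surfaces of every genus, and the sewing constraints hold as identities between convergent series. Closed theories correspond to Lagrangian algebras with trivial twist. Open-closed theories correspond to simple symmetric Frobenius algebras. The boundary determines the bulk, and every closed theory has an open-closed extension.

## 1. Introduction

### 1.1. Previous results

Kong and Runkel [KR] studied Cardy algebras, which encode the genus 0 and genus 1 constraints of an open-closed conformal field theory (CFT) over a rational vertex operator algebra. They proved three things about a simple bulk algebra. It is modular invariant exactly when it has maximal dimension. It then admits a boundary algebra. It is the full centre of any boundary algebra of nonzero dimension.

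The underlying problem is to construct the theory itself on all Riemann surfaces. They left this open for lack of control over higher genus conformal blocks. The best results known to me are the following.

- **Analytic correlators.** Huang and Kong [HK, K] treat genus 0 and 1 for rational $V$. Moriwaki [Mo2] treats bulk and boundary operator products in genus 0 without rationality.
- **Topological correlators.** These are constructed in all genera from special symmetric Frobenius algebras, in [FFRS] for semisimple modular categories and by Woike [W] in general; see also [FS]. They are vectors in spaces defined from a category.
- **The link between the two.** For rational $V$, conformal blocks form a modular functor [DW] and sewing converges [G]. The rational case of our theorems is what one expects from combining these results with [FFRS]. For non-rational $V$ no such link is known; see the introduction of [MW].
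- **Our main tools.** Gui and Zhang [GZ] proved convergence and factorization for chiral blocks of $C_2$-cofinite algebras. McRae [Mc1] proved that the module category is modular. Shimizu and Yadav [SY2] classified Lagrangian algebras.

### 1.2. Definitions

Throughout, $V=\bigoplus_{n\ge0}V_n$ is as in the abstract ("strongly finite"), with central charge $c$. Let $\mathcal C$ and $\mathcal D$ be the categories of grading-restricted generalized modules over $V$ and $V\otimes V$. Then $\mathcal D\simeq\mathcal C\boxtimes\mathcal C$ [Mc2]. The second factor is antiholomorphic, so its braiding and twist are reversed. We write $\beta$ for braidings, $\beta^2$ for double braidings and $\theta$ for twists.

A *surface* $\Sigma$ is a compact Riemann surface, possibly disconnected and possibly with boundary. Its Schottky double is $\hat\Sigma$. A *marking* $P$ is a finite set of points with local coordinates. At a boundary point the coordinate takes values in the closed upper half-plane $\mathbb H$.

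Boundary points are labelled by objects of $\mathcal C$. An interior point gives two points of $\hat\Sigma$, and is labelled by an object of $\mathcal D$. Let $\mathrm{Bl}(\Sigma;P)$ be the space of $V$-conformal blocks on $\hat\Sigma$. Its elements are linear functionals on the tensor product of the labels.

**Sewing.** Let $p',p''$ be two interior points or two boundary points. Suppose their coordinates $\xi,\varpi$ extend to disjoint discs (or half-discs) of radii $r,\rho$, with $r\rho>1$, containing no other marked point. The identification $\xi\varpi=-1$ gives a surface $\Sigma^\#$ with *neck* $1/\rho<|\xi|<r$.

If the two labels are $M$ and its contragredient $M'$, a block is sewn by summing over dual homogeneous bases. We normalize the pairing of $M$ and $M'$ to be a block for the points $0,\infty$ with coordinates $z,-1/z$. This differs from the usual convention by a rotation through $\pi$.

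**The anomaly.** Let $\Lambda(\Sigma)$ be the space of vacuum blocks of the $E_8$ lattice algebra on $\hat\Sigma$. It is a line with associative sewing isomorphisms, by (B3) and (B4) below. It serves as our model of the determinant line at central charge 8.

Let $\ell(\Sigma)$ be the complex line spanned by symbols $[e]$, for $0\ne e\in\Lambda(\Sigma)$, subject to $[te]=|t|^{c/8}[e]$. For a sphere or disc, $e_0\in\Lambda$ is the block with value 1 on the vacuum.

**Definition.** An *open-closed CFT over $V$* consists of objects $A\in\mathcal D$ and $B\in\mathcal C$, vacuum morphisms $\mathbf 1\to A$ and $\mathbf 1\to B$, and linear maps
$$Z_{\Sigma,P}:\ell(\Sigma)\to \mathrm{Bl}(\Sigma;P).$$
Here interior points are labelled by $A$ and boundary points by $B$. We require:

1. $Z$ is invariant under isomorphisms and multiplicative under disjoint unions.
2. $Z$ is flat in $P$, in the sense of (B2) below. Inserting the vacuum at a point deletes that point.
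3. The two-point functions $\kappa_A$ on the sphere and $\kappa_B$ on the disc, taken at $0,\infty$ and evaluated on $[e_0]$, are nondegenerate.
4. Identify $A'=A$ and $B'=B$ by these forms. Then every sewing takes $Z_\Sigma$ to $Z_{\Sigma^\#}$.

A *closed CFT* is the same without $B$ and without boundaries. This is the operator formalism used in [KR], now in all genera. Three-point functions make $A$ and $B$ algebras, and one-point functions give Frobenius forms $\varepsilon_A,\varepsilon_B$ (Lemma 3.1). A theory is *simple* if $A$ is a simple algebra.

A module over a commutative algebra $A$ is *local* if its action is unchanged by $\beta^2$. A simple commutative algebra is *Lagrangian* if every local module is a direct sum of copies of it.

### 1.3. Results

**Theorem A.** The map $Z\mapsto(A,\varepsilon_A)$ is a bijection on isomorphism classes between

- simple closed CFTs over $V$, and
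- Lagrangian algebras $A\in\mathcal D$ with $\theta_A=1$, together with a nonzero element of the line $\mathrm{Hom}(A,\mathbf 1)$.

**Theorem B.** The map $Z\mapsto(B,\varepsilon_B)$ is a bijection on isomorphism classes between

- simple open-closed CFTs over $V$ with $B\neq0$, and
- simple symmetric Frobenius algebras in $\mathcal C$.

The bulk algebra is the full centre $\mathcal Z(B)$. Every simple closed CFT is the closed sector of such a theory. Two of these theories have isomorphic closed sectors, up to rescaling $\varepsilon_A$, exactly when their boundary algebras are Morita equivalent.

**Corollary C.** A simple closed CFT that is reflection positive on the sphere extends to a Segal CFT on the Hilbert space completion of $A$, with Hilbert–Schmidt amplitudes.

Taking $B=V$ shows that **every strongly finite $V$ is the chiral algebra of a full open-closed CFT in all genera**. This includes the logarithmic triplet algebras, whose bulk theories were proposed in [GR].

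To my knowledge, for general non-rational $V$ both existence and classification are new already in genus one. We do not assume that $B$ is special or has nonzero dimension. For example, $B=X\otimes X^*$ is allowed for $X\neq0$ projective, and this has dimension zero when $\mathcal C$ is not semisimple. We do not treat non-simple bulk algebras or unequal left and right chiral algebras.

**Method.** We never construct a modular functor. We show that on each surface the operator product expansion has a unique solution up to scale (§§4–6). We then fix the scales (§7) and prove the converse statements (§8).

Several ideas are borrowed. Monodromy around the two cycles of a torus goes back to Verlinde and Moore–Seiberg [MS]. Lemma 5.1 adapts the description of torus blocks in [GZ2]. Measuring the anomaly against a reference theory is an idea I know from Andersen–Ueno and from Gui. Section 7 is in the spirit of Segal's treatment of one-dimensional modular functors [Se].

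## 2. Results used

### Conformal blocks

Facts (B1)–(B4) are from [GZ]. There, several points may share one label, a module over a tensor power of $V$.

**(B1)** $\mathrm{Bl}$ is finite-dimensional and is a left exact contravariant functor of the labels. Points labelled by $\mathbf 1$ can be added or deleted. We do this tacitly when a component has no marked point.

**(B2) Transport.** On a fixed surface, blocks form a local system over the space of markings. Coordinate changes act through the $L_n$ with $n\geq0$, and translation of a point acts through $L_{-1}$. A family of blocks is *flat* if it is a single-valued parallel section.

**(B3) Convergence.** Sewing series converge absolutely to blocks, locally uniformly in holomorphic families. This also holds for $\xi\varpi=-q$ with $0<|q|<r\rho$, and for several simultaneous sewings with disjoint discs. Hence sewings can be done in any order, and they commute with transport of the other points.

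**(B4) Factorization.** Sew $\Sigma_1$ to a disjoint surface $\Sigma_2$ along one or more pairs of points, keeping all other labels fixed. There is a module $F$, and a block $\mathrm{can}$ on $\Sigma_1$ with label $F'$ at the sewing points, with two properties:

- Every block on $\Sigma_1$ with label $M'$ there comes from $\mathrm{can}$ through a unique morphism $F\to M$.
- The map $v\mapsto\mathrm{can}\#v$ is an isomorphism from blocks on $\Sigma_2$ with label $F$ onto blocks on $\Sigma_1\#\Sigma_2$.

Let $Q$ be a marking of a coordinate disc around $x$ that contains no other marked point. Let $y$ be a block for $Q\cup\{\infty\}$ on the sphere, or on $\mathbb H\cup\{\infty\}$. Sewing $x$ to $\infty$ leaves $\Sigma$ unchanged and replaces $x$ by $Q$. We call this an *insertion* and write $\phi\circ y$.

**(B5) Genus zero** [HLZ, H, Mo1, GZ]. Blocks with labels $M_1,\dots,M_k$ at real points $z_1>\dots>z_k$ and label $M'$ at $\infty$ form the space $\mathrm{Hom}(M_1\otimes\dots\otimes M_k,M)$. Insertion is composition. A half-turn of two adjacent points is the braiding, and a full turn of a coordinate is the twist.

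This describes the tensor structure of $\mathcal C$, and of $\mathcal D$ on the doubled sphere. On $\mathbb H$ it gives the following.

- An interior point labelled $M$ contributes the factor $T(M)$, where $T(X\boxtimes Y)=X\otimes Y$.
- Passing between that point and its mirror image is the standard half-braiding $\sigma$ of $T(M)$.
- Moving a boundary point through $\infty$ is the rotation $\mathrm{Hom}(U\otimes W,\mathbf1)\to\mathrm{Hom}(W\otimes U,\mathbf1)$.

These statements pass from product labels to all labels by left exactness.

A small motion or coordinate change at $x$ is itself an insertion, of the identity morphism. So by (B3) and (B5), insertion at $x$ also commutes with transport of $x$.

Call a block *nondegenerate* at a set of points if it vanishes on no nonzero submodule of their joint label.

**Lemma 2.1.** If a block $\psi$ on $\Sigma_2$ is nondegenerate at the sewing points, then $u\mapsto u\#\psi$ is injective.

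*Proof.* If $u$ corresponds to $g:F\to M$, then $u\#\psi=\mathrm{can}\#(\psi\circ g)$. If this vanishes, then $\psi\circ g=0$, so $g=0$. ∎

Sewing two points of one surface is the same as sewing both to a two-pointed sphere or disc. So Lemma 2.1 applies to such sewings too.

### Tensor categories

**(C1)** $\mathcal C$ is a finite ribbon category with nondegenerate braiding [Mc1, Thm 4.5]. Hence $(T,\sigma)$ identifies $\mathcal D$ with the Drinfeld centre of $\mathcal C$ [Sh1].

**(C2)** In a finite tensor category, an algebra with no nonzero nilpotent ideal is a product of simple algebras, and simple algebras are exact [CSZ, Thm 7.1].

**(C3)** The local modules over a simple commutative algebra $A\in\mathcal D$ form a rigid finite tensor category, of Frobenius–Perron dimension $\mathrm{FPdim}(\mathcal D)/\mathrm{FPdim}(A)^2$ [SY1]. Its unit has no self-extensions [EGNO, Thm 4.4.1]. In particular, $A$ is Lagrangian exactly when $\mathrm{FPdim}\,A=\mathrm{FPdim}\,\mathcal C$.

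Call $f:T(M)\to B$ *central* if $m(f\otimes1)=m(1\otimes f)\sigma_B$, where $m$ is the product. The *full centre* [D] is the terminal central morphism $\iota:T(\mathcal Z(B))\to B$. It is a commutative algebra, and $\iota$ is an algebra map. Central algebra maps $T(A)\to B$ correspond to algebra maps $A\to\mathcal Z(B)$.

**(C4)** The map $B\mapsto\mathcal Z(B)$ is a bijection from Morita classes of simple algebras in $\mathcal C$ to isomorphism classes of Lagrangian algebras in $\mathcal D$. If $\mathcal Z(B)$ is symmetric Frobenius, the category of $B$-modules is a pivotal module category [SY2]. Its internal endomorphism algebras are then symmetric Frobenius [Sh2], so the Morita class contains a symmetric Frobenius algebra.

## 3. Genus zero

A *genus-zero datum* consists of a commutative Frobenius algebra $(A,\varepsilon_A)$ in $\mathcal D$ with $\theta_A=1$, a symmetric Frobenius algebra $(B,\varepsilon_B)$ in $\mathcal C$, and a central algebra map $\iota:T(A)\to B$. In the closed case, omit $B$ and all boundaries, here and below.

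**Lemma 3.1.**

(a) A datum defines flat families of blocks $Y_Q$, for markings $Q$ of $\mathbb C$ or $\mathbb H$, with label $A'$ or $B'$ at $\infty$. They are closed under insertion. The blocks $Z^0_P=\varepsilon\circ Y_P$ extend to flat Möbius invariant families on the sphere and the disc. Their two-point functions are symmetric and nondegenerate, and they identify $Y_Q$ with $Z^0_{Q\cup\infty}$.

(b) Every CFT restricts on spheres and discs to $[e_0]\mapsto Z^0$ for a unique datum, and is determined by that datum.

*Proof.* (a) On $\mathbb C$, let $Y_Q$ be the iterated product of $A$. Commutativity and $\theta_A=1$ make it invariant under framed braids.

On $\mathbb H$, place the points near the real axis with distinct real parts. Apply $\iota$ at the interior points and multiply in $B$ in the order of the real parts. Paths between such markings are generated by moving an interior point over a neighbour and by turning an interior coordinate. These moves fix $Y_Q$, by centrality and $\theta_A=1$.

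Closure under insertion need only be checked at one marking in each component. There it follows from the algebra axioms and the multiplicativity of $\iota$.

On the sphere, every path of markings can be moved off $\infty$. On the disc, a boundary point may also pass through $\infty$, and this fixes $Z^0$ because $\varepsilon_B$ is symmetric. The Ward identities for $L_{-1},L_0,L_1$ say that transport along a path in the Möbius group is push-forward. This gives Möbius invariance. The last assertions follow from $z\mapsto-1/z$, the Frobenius property, and insertion into the two-point function.

(b) Define $Y_Q$ from $Z_{Q\cup\infty}$ using $\kappa$, and read off the products, $\iota$ and $\varepsilon$ by (B5). Sewing and the vacuum axiom give the algebra axioms and show that $\iota$ is an algebra map. Flatness along the paths in (a) gives commutativity, $\theta_A=1$, centrality and symmetry. Axiom 3 gives the Frobenius property. Finally, every surface is sewn from spheres and discs. ∎

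**Lemma 3.2.**

(a) If $A$ is Lagrangian and $\theta_A=1$, then $\mathrm{Hom}(A,\mathbf1)$ is a line, and its nonzero elements are Frobenius forms.

(b) If $B$ is symmetric Frobenius, then $\theta_{\mathcal Z(B)}=1$.

*Proof.* (a) The $A$-module $A^*$ has trivial twist, so it is local. Comparing lengths gives $A^*\cong A$. Now apply Schur's lemma to $\mathrm{Hom}(A,\mathbf 1)=\mathrm{Hom}_A(A,A^*)$.

(b) Consider the block $\varepsilon_Bm(\iota\otimes1)$ on the unit disc, with $\mathcal Z(B)$ at the centre and $B$ at one boundary point. Carrying the boundary point once around the circle fixes this block, by centrality and symmetry. Rotating the whole marked disc through $2\pi$ fixes every block. So a full turn of the central coordinate fixes this block. Thus $\iota\,T(\theta)=\iota$, and the universal property gives $\theta=1$. ∎

## 4. Solutions of the operator product expansion

Fix a genus-zero datum with $A$ and $B$ simple.

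**Definition.** A *solution* on $\Sigma$ is a flat family $\phi_P\in\mathrm{Bl}(\Sigma;P)$, indexed by all markings, such that for every insertion
$$\phi_{(P\setminus x)\cup Q}=\phi_P\circ Y_Q.\tag{OPE}$$
Let $L(\Sigma)$ be the space of solutions.

Both sides of (OPE) are flat in $Q$, so it suffices to check it for $Q$ close to $x$. The families $Z^0$ are solutions. The tensor product of solutions is a solution on the disjoint union.

Call a marking $P\supset S$ *ample over $S$* if $P\setminus S$ meets every component of $\Sigma\setminus S$ and of $\partial\Sigma\setminus S$. Every marking containing $S$ is then obtained from $P$ by insertions at points of $P\setminus S$, followed by a transport fixing $S$. In particular, $\phi_P$ determines $\phi$.

**Lemma 4.1.** Let $S$ be one point, or two points of the same type. If $0\ne\phi\in L(\Sigma)$ and $P$ is ample over $S$, then $\phi_P$ is nondegenerate at $S$.

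*Proof.* The label $A_S$ of $S$ is $A$, $B$, $A\boxtimes A$ or $B\boxtimes B$. It is a simple algebra, since external products of simple bimodules are simple.

Let $K\subset A_S$ be the largest submodule on which $\phi_P$ vanishes. By ampleness, $\phi_{P'}$ vanishes on $K$ for every $P'\supset S$.

Take $P'$ to be $P$ with a new point next to a point of $S$. By (OPE), inserting into $\phi_P$ the product of the new label with $K$ gives zero. (At the other point of $S$, if there is one, insert the identity.) The block $\phi_P$ is nondegenerate on $A_S/K$, so by Lemma 2.1 this product lies in $K$.

A new boundary point can be placed on either side, so $K$ is a two-sided ideal. It is proper because $\phi_P\neq0$. Hence $K=0$. ∎

Write $\mathsf S$ for sewing at $p',p''$.

**Lemma 4.2.** Let $u$ be any block with label $A$ at both $p'$ and $p''$, or $B$ at both. Let $Q$ be a marking of the neck. Then
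$$\mathsf S\big(u\circ_{p'}Y_{\xi(Q)\cup0}\big)=\mathsf S\big(u\circ_{p''}Y_{\varpi(Q)\cup0}\big).$$

*Proof.* Take the block $Z^0_{\xi(Q)\cup\{0,\infty\}}$, and sew its points $\infty$ and $0$ to $p'$ and $p''$. Sewing at $p'$ first gives the left side. Sewing at $p''$ first gives the right side, by invariance under $z\mapsto-1/z$. The two agree by (B3). ∎

**Proposition 4.3.** Sewing induces injective linear maps $L(\Sigma)\to L(\Sigma^\#)$. The maps for disjoint sewings commute. In particular, $L(\Sigma)\ne0$ for every $\Sigma$.

*Proof.* Given a marking $P$ of $\Sigma^\#$, choose a circle or semicircle $|\xi|=s$ in the neck that misses $P$. Cutting there makes $P$ a marking of $\Sigma$. It avoids the sewing discs once their radii are shrunk to just above $s$ and $1/s$. Put
$$(\mathsf S\phi)_P=\mathsf S(\phi_{P\cup\{p',p''\}}).$$

Changing $s$ moves some points of $P$ from one side to the other. By (OPE) and Lemma 4.2 this does not change the result. Flatness and (OPE) are local conditions, so they follow from (B3) with $s$ fixed. So does commutation.

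If $\phi\ne0$, choose $P$ so that $P\cup\{p',p''\}$ is ample over $\{p',p''\}$. Lemmas 4.1 and 2.1 then give $(\mathsf S\phi)_P\neq0$. ∎

## 5. Handles and holes

### 5.1. Blocks on a torus

Let $E=\mathbb C/(2\pi i\mathbb Z+\omega\mathbb Z)$ with $\mathrm{Re}\,\omega<0$. Give a point $w_j$ the coordinate $e^{w-w_j}-1$. An *ordered lift* of $k$ marked points is a choice of representatives with
$$\mathrm{Re}\,w_1>\dots>\mathrm{Re}\,w_k>\mathrm{Re}(w_1+\omega).$$
Through $z=e^w$, this presents $E$ as a marked sphere sewn to itself at $0,\infty$. Let $W_j\in\mathcal D$ be the labels, and put $W=W_1\otimes\dots\otimes W_k$.

Put $D(w)=e^{wL_0+\bar w\bar L_0}$. For $g:U\otimes X\to X_1$, let $\mathcal Y_g(w)$ be the corresponding intertwining operator at $z=1$, conjugated by $D(w)$. Any $f:W\otimes X\to X$ is a composite of such morphisms $g_1,\dots,g_k$. Sewing gives the block
$$\mathrm{Tr}f=\mathrm{Tr}_X\ \mathcal Y_{g_1}(w_1)\cdots\mathcal Y_{g_k}(w_k)D(\omega).$$

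Since $D(2\pi i)=\theta$, we have
$$\mathcal Y_g(w+2\pi i)=\mathcal Y_{\tilde g}(w),\qquad \tilde g=\theta_{X_1}\,g\,(1\otimes\theta_X^{-1})=g\,\beta^2_{U,X}(\theta_U\otimes1).\tag{1}$$
Let $g:W_1\otimes X_1\to X$ and $f':W_2\otimes\dots\otimes W_k\otimes X\to X_1$. Absolute convergence lets us permute the trace cyclically:
$$\mathrm{Tr}\big(g(1\otimes f')\big)(w_1,\dots,w_k)=\mathrm{Tr}\big(f'(1\otimes g)\big)(w_2,\dots,w_k,w_1+\omega).\tag{2}$$

Fix a projective generator $G$ of $\mathcal D$ and put $R=\mathrm{End}(G)$. Let $\mathrm{Tw}(W)$ be the space of functionals $t$ on $\mathrm{Hom}(G,W\otimes G)$ such that $t(us)=t((1\otimes s)u)$ for all $s\in R$.

**Lemma 5.1.** An ordered lift gives a natural isomorphism $\mathrm{Bl}(E;W_1,\dots,W_k)\cong\mathrm{Tw}(W)$. It is constant under transport through ordered lifts. Insertions and half-turns act by composition with the morphisms given by (B5). Moreover:

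(i) $\mathrm{Tr}f$ corresponds to the functional $t_f$, where $t_f(u)$ is the trace of the operator $h\mapsto f(1\otimes h)u$ on $\mathrm{Hom}(G,X)$.

(ii) The functionals of one block for the lifts $w_k$ and $w_k+2\pi i$ differ by composition with $\beta^2_{W_k,G}(\theta_{W_k}\otimes1)$.

(iii) Let $t,t'$ be the functionals of one block for $(w_1,\dots,w_k)$ and $(w_2,\dots,w_k,w_1+\omega)$. Then
$$t'\big((1\otimes u)u'\big)=t\big((1\otimes u')u\big)$$
for all $u:G\to W_1\otimes G$ and $u':G\to W_2\otimes\dots\otimes W_k\otimes G$.

*Proof.* Apply (B4) with $\Sigma_1$ the two-pointed sphere and $\Sigma_2$ the $(k+2)$-pointed sphere. Identify $X\in\mathcal D$ with the right $R$-module $\mathrm{Hom}(G,X)$. Identify $\mathcal D\boxtimes\mathcal D$ with $R$-bimodules by $X\boxtimes X_1'\mapsto\mathrm{Hom}_{\mathbb C}(X_1,X)$.

For $M=X\boxtimes X_1'$, the blocks on $\Sigma_1$ with label $M'$ form
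$$\mathrm{Hom}_R(X_1,X)=\mathrm{Hom}_{R\text{-}R}(R,M).$$
Thus $F=R$. The blocks on $\Sigma_2$ with label $M$ form $\mathrm{Hom}(W\otimes X,X_1)$. For the free bimodule $R\otimes R=\mathrm{Hom}_{\mathbb C}(R^*,R)$, this space is $\mathrm{Hom}(G,W\otimes G)^*$.

Now apply left exactness to the presentation $R^{\otimes3}\to R^{\otimes2}\to R\to0$. The blocks with label $R$ form exactly $\mathrm{Tw}(W)$. The stated compatibilities follow from (B3) and (B5).

The trace over $X$ corresponds to the bimodule map $R\to\mathrm{End}_{\mathbb C}(X)$ sending $1$ to the identity. This gives (i).

To prove (ii) and (iii), pull back along an epimorphism from a projective object onto $W_k$. Morphisms from $G$ lift through it, so we may assume that $W$ is projective. By rigidity, blocks on $\Sigma_2$ are then morphisms from an exact functor of $M$ into the injective object $W^*$. So they depend exactly on $M$. Since $R\to\mathrm{End}_{\mathbb C}(R)$ is injective, every $t$ is of the form $t_f$.

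Now (ii) follows from (1). By (2) and (i), the two sides of (iii) are the traces of the two composites of the maps $h\mapsto f'(1\otimes h)u'$ and $h\mapsto g(1\otimes h)u$. These traces are equal. ∎

### 5.2. The key proposition

From here to the end of §7, assume that $A$ is Lagrangian and, if $B$ is present, that $A=\mathcal Z(B)$.

**Proposition 5.2.** Let $E$ be a torus with $0\neq\psi\in L(E)$, or a disc with $\psi=Z^0$. Label an interior point $p$ by an arbitrary $F\in\mathcal D$. Let $v_P\in\mathrm{Bl}(E;P\cup p)$ be a flat family, indexed by the markings $P$ of $E\setminus p$, that satisfies (OPE) at the points of $P$. Then there is a unique $g:F\to A$ with $v_P=\psi_{P\cup p}\circ g$ for all $P$.

*Proof.* The map $g\mapsto\psi\circ g$ is injective by Lemma 4.1. The family $v$ is determined by $v_x$ for a single point $x$, taken on the boundary if $E$ is a disc.

*The disc.* Write $v_x=\varepsilon_Bm(f\otimes1)$ with $f:T(F)\to B$. By (OPE), the block with two boundary points is $\varepsilon_Bm(f\otimes m)$.

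We can bring one boundary point to the other side of $p$ in two ways. Passing the nearer point under $p$ applies $\sigma$. Passing the farther point through $\infty$ gives $\varepsilon_Bm(m\otimes1)(1\otimes f\otimes1)$, by symmetry of $\varepsilon_B$. Since $v$ is flat, the results agree. Nondegeneracy of $\varepsilon_Bm$ now shows that $f$ is central. So $f=\iota\,T(g)$ for some $g$.

*The torus.* It suffices to show that the space of families has dimension at most $d=\dim\mathrm{Hom}(F,A)$. We may change the coordinate at $p$ to the standard one.

Let $t\in\mathrm{Tw}(F\otimes A)$ represent $v_x$ for the order $(p,x)$. By (OPE) and flatness, $t_2=t\circ(1\otimes m)$ represents $v_{x_1,x_2}$ for *every* ordered lift in which $p$ comes first. Moving $x_1$ past $p$, on the appropriate side, shows that $t_2\circ(\beta_{A,F}\otimes1)$ represents it for the order $(x_1,p,x_2)$.

We now work with left $A$-modules. The free module $\hat G=A\otimes G$ is a projective generator. Put $\hat R=\mathrm{End}_A(\hat G)$. Let $\Phi(M)=F\otimes M$, with $A$ acting through $\beta_{A,F}$. This functor is exact, and $t$ is a functional on
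$$\mathrm{Hom}(G,F\otimes A\otimes G)=\mathrm{Hom}_A(\hat G,\Phi\hat G).$$

Apply Lemma 5.1(iii) to the order $(x_1,p,x_2)$. For $u:G\to A\otimes G$ and $u':G\to F\otimes A\otimes G$ it gives
$$t_2\big((1\otimes u)u'\big)=t_2\big((\beta_{A,F}\otimes1)(1\otimes u')u\big).$$
Let $s\in\hat R$ and $a\in\mathrm{Hom}_A(\hat G,\Phi\hat G)$ be the $A$-linear extensions of $u$ and $u'$. The identity becomes
$$t(\Phi(s)a)=t(as).\tag{3}$$

Next let $I\subset\hat G$ be the image of the $A$-linear map
$$\delta=(m\otimes1)\big(1\otimes(\beta^2_{A,G}-1)\big):A\otimes A\otimes G\to\hat G.$$
Apply Lemma 5.1(ii) to $t_2$. Since $G$ is projective, we get
$$t\big(\mathrm{Hom}_A(\hat G,\Phi I)\big)=0.\tag{4}$$

The hexagon axiom and commutativity give $(m\otimes1)(\beta^2_{A,\hat G}-1)=\delta(\beta_{A,A}\otimes1)$. So $\hat G/I$ is the largest local quotient of $\hat G$. Since $A$ is Lagrangian, $\hat G/I\cong A^k$ for some $k\geq1$.

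Let $\mathfrak m$ be the kernel of the surjection $\hat R\to\mathrm{End}_A(A^k)=\mathrm{Mat}_k(\mathbb C)$. By (4), $t$ is a functional on $H=\mathrm{Hom}_A(\hat G,\Phi(A^k))$. We have $\mathfrak mH=0$, so by (3) it also vanishes on $H\mathfrak m$.

Under the equivalence $\mathrm{Hom}_A(\hat G,-)$, the quotient $H/H\mathfrak m$ corresponds to the largest quotient of $\Phi(A^k)$ that is a sum of copies of $A$. That quotient is $A^{kd}$, since $\mathrm{Hom}_A(\Phi A,A)=\mathrm{Hom}(F,A)$. Thus $H/H\mathfrak m$ is a $\mathrm{Mat}_k$-bimodule of dimension $k^2d$, that is, a sum of $d$ copies of $\mathrm{Mat}_k$. By (3), $t$ is a trace on it. The space of such traces has dimension $d$. ∎

## 6. Uniqueness of solutions

**Theorem 6.1.** $\dim L(\Sigma)=1$ for every connected $\Sigma$.

*Proof.* We know that $L(\Sigma)\ne0$. For the sphere, $L$ embeds in $\mathrm{Hom}(A,\mathbf1)$, which is a line.

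Any other connected surface can be cut along an analytic interior curve and written as $\Sigma'\#E$. Here $E$ is a torus or a disc, and $\Sigma'$ has one handle or one boundary circle fewer. Let $p'\in\Sigma'$ and $p''\in E$ be the sewing points, and let $\psi$ be as in Proposition 5.2. By induction it suffices to write each $\phi\in L(\Sigma)$ as the sewing of $\psi$ with some $\phi'\in L(\Sigma')$.

Fix a circle $|\xi|=s$ in the neck and a marking $P'$ on the $\Sigma'$ side. For markings $P$ on the $E$ side, (B4) gives
$$\phi_{P'\cup P}=\mathrm{can}\#v_P.$$
Sewing with $\mathrm{can}$ is injective, so $v_P$ is flat and satisfies (OPE). The $E$ side is homotopy equivalent to $E\setminus p''$, and likewise for their spaces of markings. So $v$ extends by transport to all markings of $E\setminus p''$.

Proposition 5.2 now gives a block $u_{P'}\in\mathrm{Bl}(\Sigma';P'\cup p')$ with
$$\phi_{P'\cup P}=u_{P'}\#\psi_{P\cup p''}\quad\text{for all }P.\tag{5}$$
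By Lemmas 4.1 and 2.1, $u_{P'}$ is already determined by (5) for a single $P$ with $P\cup p''$ ample over $p''$. Hence $u_{P'}$ is independent of $s$, is flat in $P'$, and satisfies (OPE) at the points of $P'$.

Let $Q$ be a marking of an annulus in the neck that separates $P'$ from $P$. By (5) and Lemma 4.2,
$$u_{P'\cup Q}\#\psi_{P\cup p''}=u_{P'}\#\psi_{Q\cup P\cup p''}=(u_{P'}\circ Y_{Q\cup0})\#\psi_{P\cup p''}.$$
Therefore
$$u_{P'\cup Q}=u_{P'}\circ Y_{Q\cup0}.\tag{6}$$

Split an arbitrary marking of $\Sigma'$ by a circle $|\xi|=s$ into an outer part $P'$ and an inner part $Q$. Define
$$\phi'_{P'\cup Q}=u_{P'}\circ Y_Q.$$
This is independent of $s$, by (6) and Lemma 3.1(a). It is flat and satisfies (OPE), because $u$ does so outside the circle and $Y$ does so inside. Thus $\phi'\in L(\Sigma')$. Finally $\phi'_{P'\cup p'}=u_{P'}$, so (5) says that $\phi$ is the sewing of $\phi'$ and $\psi$. ∎

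## 7. Fixing the scales

For connected $\Sigma$ put $\mathcal N(\Sigma)=\mathrm{Hom}(\ell(\Sigma),L(\Sigma))$, and extend by tensor products to disconnected surfaces. These are lines with associative sewing isomorphisms. For spheres and discs they contain the element $n_0:[e_0]\mapsto Z^0$. To obtain a CFT, we must extend $n_0$ to all surfaces compatibly with sewing.

**Lemma 7.1.** The elements $n_0$ are preserved when a sphere is sewn to a sphere or a disc, and when two discs are sewn at boundary points.

*Proof.* By Theorem 6.1, $Z^0\#Z^0=\lambda Z^0$ for some scalar $\lambda$. To compute it, mark one extra point on the first surface. If there is a disc, take it as the first surface and put the point on its boundary. Insert there a vector that $\varepsilon$ maps to the vacuum.

The second surface carries only its sewing point. It contributes a coordinate transform of the vacuum, which is a series of Virasoro descendants. By the unit axiom, $\lambda$ is therefore the sewing of the normalized vacuum blocks of $V$ on the doubles.

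Weight the terms of total conformal weight $n$ by $q^n$. This gives a power series $\Omega_V(q)$ with $\Omega_V(0)=1$ and $\Omega_V(1)=\lambda$. By the Virasoro Ward identities, its coefficients are polynomials in $c$ that depend only on the sewing data. These polynomials are real, because the doubled data are invariant under complex conjugation.

For the $k$-th tensor power of $E_8$ the series is $\Omega_{E_8}^k$. By polynomiality, $\Omega_V=\Omega_{E_8}^{c/8}$ as formal series. By (B3) and (B4), $\Omega_{E_8}$ is holomorphic and nowhere zero on a disc of radius greater than 1. So it is positive on $[0,1]$, and $\lambda=\Omega_{E_8}(1)^{c/8}$. Since $e_0\#e_0=\Omega_{E_8}(1)e_0$, the lemma follows. ∎

We shall use *Schiffer variation* [Ga]. This replaces a small interior disc $|\zeta|<\epsilon$ by the interior of the image of its boundary under $\zeta\mapsto\zeta+t/\zeta$. The first-order change of moduli is given by evaluating quadratic differentials at the centre. On a torus or an annulus, $dw^2$ vanishes nowhere. So these variations cover a neighbourhood in Teichmüller space.

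**Proposition 7.2.** There is a unique extension $n(\Sigma)$ of $n_0$ compatible with isomorphisms and interior sewing.

*Proof.* A *decomposition* is a finite set $\Delta$ of disjoint, analytically parametrized, simple closed interior curves such that cutting along them and capping yields spheres and discs. Sewing the elements $n_0$ gives $n(\Delta)\neq0$. We show that it does not depend on $\Delta$.

By Lemma 7.1, adding a curve does not change $n(\Delta)$. So we can replace a curve by a disjoint parallel one. Hence $n(\Delta)$ depends only on the isotopy class of $\Delta$.

Consider a torus $E$ with simple closed curves $a,b$ meeting once. The ratio $f(E,a,b)=n(a)/n(b)$ is a function on the Teichmüller space of the torus. Add to both decompositions a small contractible curve. The sphere that it cuts off contributes equally to both, so $f$ is unchanged by Schiffer variation inside that curve.

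Thus $f$ is locally constant, and hence constant. Applying $f(E,a,b)f(E,b,b')=f(E,a,b')$ to the curves of slopes $0,1,\infty$ gives $f=1$. The Farey graph is connected, so the torus is settled.

On a sphere or disc, every decomposition refines the empty one. On an annulus, every decomposition refines a core curve.

On any other connected surface, adding and removing curves turns $\Delta$ into a pants decomposition together with one curve parallel to each boundary circle. Pants decompositions are connected by two kinds of moves [Ha]. A move in a four-holed sphere preserves $n$, because both sides refine a common decomposition. A move in a one-holed torus changes $n$ by the factor $f=1$.

So $n(\Sigma)$ is well defined and invariant under isomorphisms. Given an interior sewing, choose a decomposition that misses the sewing discs and add the neck curve. This shows compatibility. ∎

**Proposition 7.3.** Given $(B,\varepsilon_B)$, exactly one $\varepsilon_A$ makes $n$ compatible with boundary sewing. Rescaling $\varepsilon_B$ by $\mu$ rescales this $\varepsilon_A$ by $\mu^2$.

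*Proof.* A boundary sewing has as its seam an arc $\gamma\subset\Sigma^\#$. Put $g=\mathsf S\,n(\Sigma)/n(\Sigma^\#)$.

Take a regular neighbourhood of the union of $\gamma$ and the boundary circles that it meets. Cut along the interior boundary curves of this neighbourhood and cap them. By Proposition 7.2 and associativity, $g$ equals its value for the capped neighbourhood.

If both ends of $\gamma$ lie on one circle, the capped neighbourhood is a disc. Then $g=1$ by Lemma 7.1.

Otherwise it is an annulus, and $\gamma$ joins its two boundary circles. Two disjoint such arcs give the same $g$: cut along both and use Lemma 7.1. Any two such arcs are joined by a chain of successively disjoint ones. So $g$ depends only on the modulus. As before, it is unchanged by Schiffer variation away from $\gamma$. Hence it is a single nonzero constant.

The numerator of this constant is one disc correlator contracted with $\kappa_B^{-1}$. The denominator is two disc correlators contracted with $\kappa_A^{-1}$. Rescaling $(\varepsilon_A,\varepsilon_B)$ by $(\lambda,\mu)$ therefore multiplies $g$ by $\lambda/\mu^2$. ∎

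With this choice, $Z_{\Sigma,P}(x)=n(\Sigma)(x)_P$ satisfies axioms 1–4.

These correlators are real-analytic in the moduli. Indeed, Schiffer variations at finitely many points cover a neighbourhood in Teichmüller space. They amount to sewing on spheres whose coordinates depend holomorphically on $t$. So (B3) applies on the double, with $t$ and $\bar t$ treated as independent variables.

## 8. The conditions are necessary

**Proposition 8.1.** The bulk algebra of a simple closed CFT is Lagrangian.

*Proof.* By (C3) it suffices to show that $A$ is the only simple local module. Suppose that $M\not\cong A$ is another. Let $N$ be its dual local module, and let $\mathrm{ev}:N\otimes M\to A$ be the evaluation. It is a surjective, $A$-balanced bimodule map. Write $l$ and $r$ for left and right actions. The twists $\theta_M$ and $\theta_N$ are $A$-linear, so they are scalars.

*Step 1: an identity of traces.* Take a torus $E$ and insert $\mathrm{ev}$ into the one-point correlator at $x$. This gives a block $v$ with $M$ at $x$ and $N$ at a nearby point $y$. Turning coordinates, or moving $y$ around $x$, only rescales $v$.

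Present $E$ as in §5.1, with $(y,x)$ an ordered lift. By the sewing axiom, $v$ is a nonzero multiple of
$$\mathrm{Tr}\big(m(\mathrm{ev}\otimes1_A)\big)=\mathrm{Tr}\big(\mathrm{ev}(1_N\otimes r_M)\big).$$
By (1), moving $y$ along the straight loop of period $2\pi i$ multiplies $v$ by a scalar.

The sewing axiom lets us take any primitive period in the role of $2\pi i$. The straight loops of two basis periods generate $\pi_1(E\setminus x,y)$. So the line $\mathbb Cv$ is invariant under this whole group.

Now pass to the order $(x,y)$ in two ways: by (2), and by a half-turn of $y$ around $x$. The results must be proportional. With $W=M\otimes N$, this gives
$$t_{f_1}=\lambda t_{f_2},\qquad\lambda\neq0,\tag{7}$$
where
$$f_1=r_M(1_M\otimes\mathrm{ev}):W\otimes M\to M,\qquad f_2=m(\mathrm{ev}\,\beta_{M,N}\otimes1_A):W\otimes A\to A.$$

*Step 2: the identity is impossible.* Put $X_1=M$ and $X_2=A$. Both maps are balanced:
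$$f_j(1_M\otimes r_N\otimes1)=f_j(1_W\otimes l_{X_j}).$$
Given $a:G\to W\otimes A\otimes G$, put $u=(1_M\otimes r_N\otimes1_G)a$. By Lemma 5.1(i),
$$t_{f_j}(u)=\mathrm{tr}\big(h\mapsto f_j(1_W\otimes\hat h)a\big),$$
where $\hat h:A\otimes G\to X_j$ is the $A$-linear extension of $h:G\to X_j$.

Let $\pi:\Pi\to A$ be the projective cover of $A$ among left $A$-modules. It is a summand of $A\otimes G$, with inclusion $i$ and projection $\mathrm{pr}$. Let $h_0:G\to A$ be the map with $\hat h_0=\pi\,\mathrm{pr}$. Since $f_2(1\otimes\pi)$ is surjective and $G$ is projective, there is $a_0:G\to W\otimes\Pi$ with $f_2(1\otimes\pi)a_0=h_0$. Take $a=(1\otimes i)a_0$.

Since $\mathrm{Hom}_A(\Pi,M)=0$, we get $t_{f_1}(u)=0$. For $h:G\to A$ we have $\hat h\,i=\mu(h)\pi$, where $\mu$ is a linear functional with $\mu(h_0)=1$. So $t_{f_2}(u)$ is the trace of $h\mapsto\mu(h)h_0$, which is 1. This contradicts (7). ∎

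**Proposition 8.2.** In a simple open-closed CFT with $B\ne0$, the algebra $B$ is simple, and $\iota$ identifies $A$ with $\mathcal Z(B)$.

*Proof.* Suppose that $I,J$ are nonzero ideals of $B$ with $IJ=0$. Consider the annulus correlator with one point on each boundary circle, restricted to $I\otimes J$.

Cut along an arc joining the two circles. The resulting disc correlator factors through the product $IBJB=0$. So the annulus correlator vanishes.

Cut instead along the core curve. This gives the sewing of the disc blocks
$$\varepsilon_Bm(\iota\otimes1)|_{T(A)\otimes I}\qquad\text{and}\qquad\varepsilon_Bm(\iota\otimes1)|_{T(A)\otimes J}.$$
Both are nonzero, since a Frobenius form vanishes on no nonzero ideal. The largest subobject of $A$ on which either one vanishes is an ideal, and so is zero. By Lemma 2.1 the sewing is nonzero, a contradiction.

So $B$ has no nonzero nilpotent ideal and is not a nontrivial product. By (C2) it is simple.

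The algebra map $A\to\mathcal Z(B)$ is injective because $A$ is simple. Both algebras are Lagrangian, by Proposition 8.1 and (C4). They have the same Frobenius–Perron dimension, so the map is an isomorphism. ∎

## 9. Proofs of the main results

**Theorem A.** By Lemma 3.1(b) and Proposition 8.1, the map is well defined and injective. Conversely, Lemma 3.2(a) turns any pair $(A,\varepsilon_A)$ into a closed genus-zero datum. Theorem 6.1 and Proposition 7.2 extend it to a CFT. ∎

**Theorem B.** Let $(B,\varepsilon_B)$ be a simple symmetric Frobenius algebra. By (C4) and Lemma 3.2, $A=\mathcal Z(B)$ completes it to a genus-zero datum. Propositions 7.2 and 7.3 extend this to a CFT for exactly one $\varepsilon_A$. By Proposition 8.2 and Lemma 3.1(b), every simple open-closed CFT with $B\ne0$ arises in this way.

Now take a simple closed CFT. Its bulk algebra is commutative Frobenius with trivial twist, and hence symmetric. By (C4) it is $\mathcal Z(B)$ for some simple symmetric Frobenius $B$. By Proposition 7.3 we can rescale $\varepsilon_B$ to obtain the given $\varepsilon_A$. By Theorem A, the closed sector is then the given theory.

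The statement on Morita equivalence follows from (C4) and Theorem A. ∎

**Corollary C.** The mirror of a marked surface is the conjugate surface, with each coordinate $\zeta$ replaced by $-\bar\zeta$. *Reflection positivity on the sphere* means that $A$ has a weight-preserving antilinear involution $\Theta$ such that

- $\kappa_A(\Theta a,b)$ is a positive definite inner product, and
- $Z^0_{\bar P}(\Theta a_1,\dots,\Theta a_n)=\overline{Z^0_P(a_1,\dots,a_n)}$.

The second identity is preserved by sewing. So it holds, up to a nonzero scalar, on every closed surface.

Let $\Sigma$ be closed, with coordinates that extend to disjoint discs of radius greater than 1. Removing the unit discs gives a general Segal surface with analytically parametrized boundary. Sew $\Sigma$ to its mirror at all marked points. In a homogeneous orthonormal basis $(a_i)$ of $A$, the sewing series is a nonzero multiple of
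$$\sum_{i_1,\dots,i_n}|Z_\Sigma(a_{i_1},\dots,a_{i_n})|^2.$$
It converges by (B3). So for any division of the points into incoming and outgoing ones, $Z_\Sigma$ defines a Hilbert–Schmidt operator. By axiom 4, gluing of surfaces becomes composition of these operators. ∎

## References

- [CSZ] K. Coulembier, M. Stroiński, T. Zorman, *Simple algebras and exact module categories*, arXiv:2501.06629.
- [D] A. Davydov, *Centre of an algebra*, Adv. Math. 225 (2010).
- [DW] C. Damiolini, L. Woike, *Modular functors from conformal blocks of rational vertex operator algebras*, 2025.
- [EGNO] P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, *Tensor Categories*, AMS, 2015.
- [FFRS] J. Fjelstad, J. Fuchs, I. Runkel, C. Schweigert, *TFT construction of RCFT correlators V*, Theory Appl. Categ. 16 (2006).
- [FS] J. Fuchs, C. Schweigert, *Consistent systems of correlators in non-semisimple conformal field theory*, arXiv:1604.01143.
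- [G] B. Gui, *Conformal blocks: vector bundle structures, sewing, and factorization*, arXiv:2605.17020.
- [Ga] F. Gardiner, *Schiffer's interior variation and quasiconformal mapping*, Duke Math. J. 42 (1975).
- [GR] M. Gaberdiel, I. Runkel, *From boundary to bulk in logarithmic CFT*, J. Phys. A 41 (2008).
- [GZ] B. Gui, H. Zhang, *Analytic conformal blocks of $C_2$-cofinite vertex operator algebras* I–III. Part II (connections and convergence), arXiv:2411.07707. Part III (factorization), arXiv:2503.23995.
- [GZ2] B. Gui, H. Zhang, *How are pseudo-$q$-traces related to (co)ends?*, arXiv:2508.04532.
- [H] Y.-Z. Huang, *Cofiniteness conditions, projective covers and the logarithmic tensor product theory*, J. Pure Appl. Algebra 213 (2009).
- [Ha] A. Hatcher, *Pants decompositions of surfaces*, arXiv:math/9906084.
- [HK] Y.-Z. Huang, L. Kong, *Full field algebras*, Comm. Math. Phys. 272 (2007); *Modular invariance for conformal full field algebras*, arXiv:math/0609570.
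- [HLZ] Y.-Z. Huang, J. Lepowsky, L. Zhang, *Logarithmic tensor category theory* I–VIII, arXiv:1012.4193 and sequels.
- [K] L. Kong, *Open-closed field algebras*, arXiv:math/0610293; *Cardy condition for open-closed field algebras*, arXiv:math/0612255.
- [KR] L. Kong, I. Runkel, *Cardy algebras and sewing constraints, I*, arXiv:0807.3356.
- [Mc1] R. McRae, *Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras*, arXiv:2611.17732.
- [Mc2] R. McRae, *Deligne tensor products of categories of modules for vertex operator algebras*, 2023.
- [Mo1] Y. Moriwaki, *Vertex operator algebra and parenthesized braid operad*, arXiv:2209.10443.
- [Mo2] Y. Moriwaki, *Convergence and operadic compatibility of bulk and boundary OPEs in two-dimensional conformal field theory*, arXiv:2410.02648.
- [MS] G. Moore, N. Seiberg, *Classical and quantum conformal field theory*, Comm. Math. Phys. 123 (1989).
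- [MW] L. Müller, L. Woike, *Modular functors with singularities from vertex operator algebras beyond rigidity and finiteness*, arXiv:2608.28579.
- [Se] G. Segal, *The definition of conformal field theory*, in Topology, Geometry and Quantum Field Theory, Cambridge, 2004.
- [Sh1] K. Shimizu, *Non-degeneracy conditions for braided finite tensor categories*, Adv. Math. 355 (2019).
- [Sh2] K. Shimizu, *Relative Serre functor for comodule algebras*, J. Algebra 634 (2023).
- [SY1] K. Shimizu, H. Yadav, *Commutative exact algebras and modular tensor categories*, 2024.
- [SY2] K. Shimizu, H. Yadav, *Lagrangian algebras and Brauer–Picard groupoids of finite tensor categories*, arXiv:2611.40776.
- [W] L. Woike, *The construction of correlators in finite rigid logarithmic conformal field theory*, arXiv:2507.22841.
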